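\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathcal T}
\def\A{\mathcal A}
\def\dg{^\circ}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Uniform tilings: classification in dimensions three and four by local mirrors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A face-to-face tiling of Euclidean space is uniform if its tiles are convex uniform polytopes and its symmetries act transitively on its vertices. We prove that the known list of 28 uniform tilings of $\R^3$ is complete, and that $\R^4$ has exactly 146, three more than Olshevsky listed. Both results follow from a classification, in every dimension, of the uniform tilings whose tiles are among the known uniform polytopes.
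\end{abstract}

\section{Introduction and preliminaries}

Following Coxeter \cite{Cox35}, call a convex polytope \emph{uniform} if it is a point, a segment or a regular polygon, or if it has dimension at least three, is vertex-transitive and has uniform facets. A face-to-face tiling of $\R^d$ is \emph{uniform} if its tiles are uniform polytopes and its symmetry group is transitive on its vertices. All edges will have length 1, and isometric tilings are identified.

The plane has 11 uniform tilings \cite{GS}. Andreini \cite{And} attempted the enumeration in $\R^3$ in 1905. Gr\"unbaum \cite{Gru} and, independently, Johnson corrected his list to one with 28 members; see also \cite{DS} and the survey \cite{Mart}. Olshevsky \cite{Ols} listed 143 tilings of $\R^4$. To the best of our knowledge, no proof of completeness has been given for either list. The possible tiles, on the other hand, are known: the uniform 4-polytopes were enumerated by Conway and Guy \cite{CG}, and M\"oller \cite{Mol} proved that enumeration complete.

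We show that there are exactly 28 uniform tilings of $\R^3$ and exactly 146 of $\R^4$ (Corollary \ref{cor:count}). This follows from Theorem \ref{thm:main}, which holds in all dimensions. For $d\ge5$ that theorem assumes that the tiles are among the known uniform polytopes. Its answer includes an infinite family of \emph{hinged tilings}, which we have not seen described for $d>2$.

The approach comes from Marc's theorem \cite{Marc} that a graph with a mirror automorphism for every edge is the Cayley graph of a finite Coxeter group. There a mirror is determined on the convex cycles that it crosses, and is carried along paths by conjugation. In a tiling, the bisector of an edge is usually a mirror of each tile containing the edge. Marc's conjugation identity extends these local mirrors to global ones, provided that they also respect the pairs of incident edges lying in no common tile. Our work is to classify these pairs. For this we use empty spheres, as in Delaunay \cite{Del} and Gabriel and Sokal \cite{GaS}, and the classical method of summing dihedral angles.

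First we recall Wythoff's construction \cite{Cox35,Cox73}. Take a finite or cocompact discrete reflection group $W$, and ring at least one node in each component of its diagram. After scaling, a chamber contains a point $v$ at distance $1/2$ from the ringed mirrors and lying on the others. The convex hull, or the Delaunay tiling, of $Wv$ is uniform, and is called \emph{Wythoffian}. Up to the stabilizer of $v$, its faces at $v$ are given by the sets of nodes having a ring in each component. Every edge is bisected by a mirror. We always take $W$ to be generated by these mirrors. Equivalently, every class of nodes connected by odd bonds contains a ring.

The \emph{exceptional} polytopes are the $n$-gonal antiprisms ($n\ge4$), the snub cube, the snub dodecahedron, the snub 24-cell and the grand antiprism. A polytope is \emph{standard} if it is a product of Wythoffian and exceptional ones. Products are always orthogonal, and a polytope or tiling that is not a product is \emph{prime}. By \cite{CG,Mol}, \emph{every uniform polytope of dimension at most 4 is standard}. So are all the known ones. We write $\Delta_n$ for the regular $n$-simplex and
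\[
h_n=\sqrt{\frac{n+2}{2n+2}}
\]
for the altitude of $\Delta_{n+1}$. Dihedral angles are quoted to two decimals; see \cite{Joh} for polyhedra and \cite{Cox73,Cox85} for the exceptional 4-polytopes.

Two classical non-Wythoffian tilings are the snub hexagonal tiling $3.3.3.3.6$ and the snub 24-cell honeycomb of $\R^4$ \cite{Cox73}. The others are built from the Delaunay tiling $\A_p$ of the lattice generated by the roots $[ab]=(e_a-e_b)/\sqrt2$, $0\le a,b\le p$. Its tiles are hypersimplices. The edges of a tile at the origin are the $[ab]$ with $a\in I$, $b\notin I$, for some set $I$.

Add an index $s$. The part of $\A_{p+1}$ between two consecutive lattice hyperplanes $x_s=\mathrm{const}$ is a \emph{slab} over $\A_p$. Its top is its bottom shifted by $[s0]$, a vector with height $h_p$ and horizontal part $g$. For $p\ge2$, replacing $g$ by $-g$ gives a second slab. Fix a base $\A_0\times\A_{p_1}\times\dots\times\A_{p_r}$ with all $p_m\ge1$. A \emph{layer} is the product of a slab over one factor with all the other factors, so the point $\A_0$ gives a layer of prisms. A \emph{laminate} is a two-way infinite face-to-face stack of layers.

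Add a second index $t$. Confining both $x_s$ and $x_t$ between consecutive values cuts from $\A_{p+2}$ a \emph{column}. Its cross-section is a rhombus whose sides $u,u'$ have length $h_p$ and form the angle $\arccos\frac1{p+2}$. Let $J$ be a quarter turn. Tile the plane with translates of the rhombi $(u,u')$, $(Ju,Ju')$ and the squares $(u,Ju)$, $(u',Ju')$, so that each vertex is surrounded by an acute angle, a square, an obtuse angle and a square. This is the snub square tiling with its triangles merged in pairs and then flexed. Over each vertex place a copy of $\A_p\times\A_p$. Shift it by $(g,0)$ for each step $u$ or $u'$, and by $(0,g)$ for each step $Ju$ or $Ju'$. Over each rhombus place the product of a column and $\A_p$, and over each square the product of two slabs. This is the \emph{hinged tiling} of $\R^{2p+2}$. It is uniform, since the translations of the planar tiling lift to it, and so does the quarter turn about the centre of a square, acting on $\A_p\times\A_p$ by $(a,b)\mapsto(-b,a)$. For $p=0$ it is the snub square tiling.

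The \emph{rays} at a vertex $v$ are the unit vectors along its edges, and $E_v$ is the set of them. Its \emph{components} are the connected components of the relation of non-orthogonality. The following components will occur.
\begin{itemize}
\item $L_{p,q}$, $p+q\ge1$, occurs between layers belonging to different factors $\A_p,\A_q$. It consists of two horizontal root systems, its \emph{fibres}, and of the two \emph{wings} of $p+1$ and $q+1$ rays entering the layers.
\item $M_p$, $p\ge2$, occurs between a slab and its mirror image. It has one fibre and two wings.
\item $X_p$, $p\ge1$, occurs in the hinged tiling. Its acute \emph{family} consists of a fibre $\{[ab]\}$ and two wings $\{[sb]\}$, $\{[tb]\}$. Its obtuse family, in a second lattice, consists of a fibre $\{[ab]\}$, two wings $\{[sb]\}$, $\{[bt]\}$ and the \emph{diagonal} $[st]$.
\item $\Phi\subset\R^4$ consists of the eight rays $e_a$, $\omega-e_a$, where $\omega=\frac12(1,1,1,1)$, and the six rays $-(e_a+e_b)/\sqrt2$. It occurs in the Wythoffian tiling of type $\tilde F_4$ with both end nodes ringed.
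\end{itemize}
In $L_{p,q}$ and $M_p$, a family is a wing together with its fibre.

\section{Results}

We begin with the facts about a single tile. A \emph{cover} of a face is a face of one more dimension containing it.

\begin{lem}\label{lem:tile}
Let two facets $F_1,F_2$ of a standard polytope $F$ meet in a ridge $G$ at the angle $\varphi$.
\begin{enumerate}
\item[(a)] If $\varphi\le90\dg$, then either $\varphi=90\dg$ and $F_1,F_2$ come from different factors of $F$, or a reflection fixing $G$ exchanges them. Always $\varphi\ge60\dg$, with equality only for $F=\Delta_2\times G$.
\item[(b)] Let $F$ be Wythoffian, $F_1=\Delta_{n+1}\times R$, $G=\Delta_n\times R$, $n\ge1$ and $\varphi\ge90\dg$. Then either $F=\Delta_{n+1}\times R'$ and $\varphi=90\dg$, or $\cos\varphi\le-1/(n+2)$. If equality holds, then $F=D\times R$. Moreover, at a vertex of $G$ there is a unit vector $z$ with $\ip z\alpha=-1/2$ for all rays $\alpha$ of $\Delta_{n+1}$, and one of the following holds. Either $z$ is the only further ray of $D$ and spans a hexagon with each $\alpha$, or $D$ is a hypersimplex with the further rays $\alpha+z$.
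\item[(c)] Let $S\times Q$ be a face of $F$, with $S$ prime of dimension at least 2. If all its covers have the form $S\times Q'$, then $S$ is a factor of $F$.
\item[(d)] If $F$ is Wythoffian, an obtuse angle between two of its rays has cosine $-\cos(2\pi/m)$ for an integer $m$. Here $m\in\{5,6,8,10\}$, unless the rays span a polygon that is a factor of $F$.
\end{enumerate}
\end{lem}

\begin{proof}
Exceptional polytopes have only obtuse dihedral angles, and all their faces of dimension at least 3 are prime. So let $F$ be Wythoffian. Identify the nodes with unit simple roots, and let $G$ be given by all nodes except $x,y$. There are two cases. In the first, the facets are obtained by adding $x$ and $x'=y$ to $G$. In the second, $y$ is unringed and bonded only to $x$, by an odd bond $m$. Then the facets are obtained by adding $x$ and its reflection $x'$ in $y$. In both cases $\varphi$ is the angle between the components $q,q'$ of $x,x'$ orthogonal to $G$.

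Inverse Gram matrices of connected diagrams are positive. So in the first case $\varphi>90\dg$, unless $x$ and $y$ lie in different components. In the second case the two roots have the same component $p$ along $G$, and $\cos\varphi=(-\cos(2\pi/m)-|p|^2)/(1-|p|^2)$. This gives (a).

In (b), $\Delta_{n+1}$ is given by a chain $\gamma_1,\dots,\gamma_n,x$ with only $\gamma_1$ ringed, and $q=x+\sum_l l\gamma_l/(n+1)$ has length $h_n$. In the second case $m=5$, and the inequality is strict. In the first case we get the product if $y$ is not bonded to the chain, and $\cos\varphi<-1/2$ if it is bonded to $x$. If it is bonded to $\gamma_l$, then $\ip qy\le-l/(2n+2)$ and $|q'|\le h_n$. This gives the inequality. Equality requires that $y$ has only one bond, a simple one to $\gamma_1$. Put $z=y$; the two outcomes correspond to $y$ being ringed or not.

A reflection can exchange only one-dimensional factors, so a connected diagram gives a prime polytope or a cube. Hence in (c) the face $S$ is given by a component of the diagram of $S\times Q$. No other node is bonded to this component, since adding it would give a cover of another form. Finally, (d) lists the obtuse angles in polygons and in root systems of higher rank.
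\end{proof}

From now on $\T$ is a uniform tiling with standard tiles. The circumcentre $c_G$ of a face $G$ is its centroid, so it lies in the relative interior of $G$. The centres of two adjacent tiles thus lie on their own sides of the common facet. By Delaunay's lemma \cite{Del}, $\T$ is the Delaunay tiling of its vertex set. In particular, distinct vertices are at distance at least 1, with equality only for edges.

For each cover $G'$ of $G$ write $c_{G'}-c_G=\rho_xx$ with $|x|=1$, $\rho_x>0$. We call $x$ a \emph{direction} at $G$. The directions generate a complete fan in the normal space of $G$, and two are \emph{adjacent} if their covers lie in a face of dimension $\dim G+2$. The Voronoi face dual to $G$ is $c_G+\{u:\ip xu\le\rho_x\text{ for all }x\}$, which has $c_G$ in its relative interior. Hence all the vertices not in $G$ lie strictly outside the sphere through $G$ centred at $c_G$. For a vertex $v$ of $G$ and a ray $\gamma$ at $v$ not in $G$, this says
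\begin{equation}\label{eq:empty}
\ip\gamma{c_G-v}<1/2 .
\end{equation}
Conversely, if $\ip\gamma u\le1/2$ for all $\gamma\in E_v$, then the rays attaining equality are those of a face.

\begin{lem}\label{lem:twin}
Let $x\ne z$ be directions at $G$.
\begin{enumerate}
\item[(a)] If $\ip xz>0$, then $x$ and $z$ are adjacent. Hence $\ip xz\le1/2$, and a reflection fixing $G$ exchanges their covers. We then call them \emph{twins}.
\item[(b)] If $x,z$ are neither adjacent nor opposite, then one of them, say $x$, has a twin $y$ with $\ip yz\ge\ip xz+\lambda(1-\ip xy)$. Here $\lambda>-\ip xz\ge0$, and $\lambda=1$ if $\rho_x=\rho_z$.
\end{enumerate}
\end{lem}

\begin{proof}
The empty sphere of the cover of $z$ gives $\rho_z\ip yz<\rho_y$ for all $y\ne z$. Let $x,z$ be neither adjacent nor opposite, and choose $u=ax+bz$ with $\ip xu=\rho_x$ and $\ip zu=\rho_z$. By the last inequality and its analogue for $x$, we have $a,b>0$. Since $u$ lies on the hyperplane of $z$, it is not interior to the Voronoi facet of $x$. So some $y$ adjacent to $x$ has $\ip yu\ge\rho_y$. If $y$ is a twin of $x$, then $\rho_y=\rho_x=a+b\ip xz$, and
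\begin{equation}\label{eq:gain}
\ip yz\ge\ip xz+\tfrac ab(1-\ip xy).
\end{equation}
Suppose (a) fails, and take a non-adjacent pair with $\ip xz>0$ maximal. Then $b<\rho_z$, so $b\ip yz<\rho_y$, and hence $\ip yx>0$. Thus $y$ is a twin of $x$. By \eqref{eq:gain} and maximality, it is also a twin of $z$. So $a=b$, and \eqref{eq:gain} gives $\ip yz+\ip xy>1$, contrary to Lemma \ref{lem:tile}(a). In (b), $\ip yu>0$ and (a) show that $y$ is a twin of $x$ or of $z$, and \eqref{eq:gain} or its analogue applies.
\end{proof}

Thus two rays at a vertex have inner product $1/2$ or at most $0$. In the first case they span a triangle, and we call them \emph{joined}. A \emph{clique} is a set of pairwise joined rays. Two rays are \emph{compatible} if they lie in a common tile. By \eqref{eq:empty},
\begin{equation}\label{eq:hex}
\text{if $\alpha,\beta$ span a hexagon, then no ray is joined to $\alpha$ and orthogonal to $\beta$.}
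\end{equation}

\begin{lem}\label{lem:right}
Orthogonal rays $\alpha,\beta$ are compatible. They span a square unless some ray $\gamma$ is joined to both. Every such $\gamma$ lies in each face containing $\alpha$ and $\beta$, and $\alpha+\beta-\gamma$ is a ray.
\end{lem}

\begin{proof}
The vector $u=(\alpha+\beta)/2$ defines a face with centre $v+u$ and radius $1/\sqrt2$. Its rays are $\alpha,\beta$ and the rays joined to both. It is vertex-transitive and has two antipodal vertices, so it is centrally symmetric. As its vertices are at distance at least 1, it is a cross-polytope.
\end{proof}

\begin{lem}\label{lem:split}
If every edge of $\T$ is parallel to a subspace $U$ or to $U^\perp$, then $\T$ is the product of uniform tilings of $U$ and $U^\perp$. The prime factors of $\T$ are unique.
\end{lem}

\begin{proof}
A ray in $U$ and a ray in $U^\perp$ span a square. So the rays in either subspace are unchanged along the edges in the other. Hence the vertex set is a product, and so is its Delaunay tiling. The prime factors correspond to the components of the set of all edge vectors. A symmetry taking $(v_1,v_2,\dots)$ to $(v_1',v_2,\dots)$ permutes them. Cancelling congruent pointed factors gives a symmetry of the first factor taking $v_1$ to $v_1'$.
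\end{proof}

Call the exceptional polytopes, the icosahedron, the icosidodecahedron and the 600-cell \emph{special}.

\begin{lem}\label{lem:special}
If $\T$ has a special face, then the snub 24-cell honeycomb is a factor of $\T$.
\end{lem}

\begin{proof}
Let $S$ be a prime face of maximal dimension containing a special face. It is exceptional or of type $H_3$ or $H_4$, and all its covers are prisms. By Lemma \ref{lem:tile}(c), the tiles containing it have the form $S\times Y$. Fix one.

Let $S'$ be a prime facet of $S$, and let $x$ be the direction of $S$ at $S'$. The directions adjacent to $x$ belong to prisms over $S'$, and their cones fill $x^\perp$. Any further direction $c\ne-x$ is a twin of one of them, so it also belongs to a prism. If such a $c$ exists and $-x$ is a direction, then $-x$ is a twin of $c$. So either all covers of $S'$ other than $S$ are prisms, or $-x$ belongs to a prime face $F$ and all directions other than $\pm x$ lie in $x^\perp$. By Lemma \ref{lem:tile}(a),(c), the tile across $S'\times Y$ is $S'\times Y'$ or $F\times Y$ respectively. In the first case its angles at the facets of $S'$ are right angles, and we say that the neighbour of $S$ is a prism. We now sum the angles around $S''\times Y$, where $S''$ is a ridge of $S$.

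Let $\dim S=3$. Two triangles of an $n$-gonal antiprism meet at the angle with cosine $(1-4\cos\frac\pi n)/3$. In degrees, for $n=4,5,\dots$, this is
\[
127.55,\ 138.19,\ 145.22,\ 150.22,\ 153.96,\ 156.87,\ 159.19,\ 161.08,\ 162.66,\ \dots
\]
For the icosahedron and the two snubs the angles are $138.19\dg$, $153.23\dg$ and $164.18\dg$. All other angles of special polyhedra are at least $142.62\dg$, except at the bases of antiprisms.

Suppose that two special polyhedra share a triangle. Some edge of it is a base edge in neither. If the next faces at this edge are both triangles, they form an angle below $105\dg$. Two triangles on an edge form the angle $70.53\dg$ or at least $109.47\dg$. So two of the listed angles would sum to $289.47\dg$, which is false. Otherwise the next faces form an acute angle. By Lemma \ref{lem:twin}(a) this is a dihedral angle of a uniform polyhedron, and so they are squares at $60\dg$. But two snub cubes leave $74.03\dg$.

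So the neighbour across a triangle is not special. Its angle and the number of sides of its next face form one of the pairs
\[
(70.53,3),\ (109.47,3\text{ or }6),\ (90,4),\ (125.26,4\text{ or }8),\ (142.62,10),\ (144.74,4),\ (159.09,4).
\]
At an edge between two triangles of $S$, the other tiles fill more than $180\dg$ and at most $232.45\dg$. Two tiles with matching faces fill $218.94\dg$ or $215.26\dg$. More tiles must be three tetrahedra, which fill $211.59\dg$. The angle of $S$ would be $141.06\dg$, $144.74\dg$ or $148.41\dg$, and none of these occurs. Only the icosidodecahedron remains, and it leaves $217.38\dg$. Across a pentagon the pairs are $(90,4)$, $(116.57,5)$, $(142.62,3\text{ or }6)$ and $(148.28,4)$. Two matching tiles fill $180\dg$, $213.15\dg$, $215.26\dg$ or over $234\dg$, and three tiles fill over $220\dg$. A contradiction.

So $\dim S=4$, and we take $S''$ to be a triangle. By Lemma \ref{lem:tile} and its proof, the angles of a uniform 4-polytope at a triangle obey the following rules. A prism meets a cell that is not a prism at $90\dg$ or at least $120\dg$. An acute angle not between prisms is $\theta=\arccos\frac14=75.52\dg$. A tetrahedron meets a tetrahedron at $\theta$ (in the 5-cell), at $120\dg$ (in the 16-cell), or at a larger angle. It meets any other cell, except a prism, at $180\dg-\theta$ or more.

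If $S$ has type $H_4$ and a special cell, this cell meets a prime cell along a triangle at $157.76\dg$. The neighbour across the special cell is a prism, a snub 24-cell or of type $H_4$. Its angle is $90\dg$, $120\dg$, $142.24\dg$ or $157.76\dg$. This leaves $112.24\dg$, $82.24\dg$, $60\dg$ or $44.48\dg$ for a single tile, contrary to the rules.

Otherwise $S$ is the 600-cell, the grand antiprism or the snub 24-cell. Two of its tetrahedra meet at $240\dg-\theta$. By the rules, the remaining $120\dg+\theta$ is filled by one 5-cell and one 16-cell. So the adjacency graph of the tetrahedra of $S$ is bipartite. The first two polytopes have five tetrahedra around some edge, hence $S$ is the snub 24-cell.

This polytope has 24 icosahedra, 96 tetrahedra adjacent to icosahedra, and 24 further tetrahedra adjacent to those. An icosahedron and a tetrahedron leave $217.76\dg$. This can be filled only by a 5-cell and a second snub 24-cell at $142.24\dg$. So the neighbours across all tetrahedra are determined. On each icosahedron the two snub 24-cells have the same twelve triangles adjacent to tetrahedra. This determines the second one, because all 24 symmetries of the icosahedron preserving these triangles extend to $S$.

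The same argument applies to the copy $\mathcal S$ of the snub 24-cell honeycomb containing $S$. In $\mathcal S$ the snub 24-cells are connected through icosahedra, and every other tile is adjacent to one of them. Hence $\T$ contains $\mathcal S\times Y$ for every $Y$. Repeating this for the translates of $S$ along the edges of the faces $Y$, we reach every vertex. Lemma \ref{lem:split} applies.
\end{proof}

Until Theorem \ref{thm:main} we assume that $\T$ has no special face. All faces are then Wythoffian, so a face is determined by its rays at one vertex. Let $s_\alpha$ be the linear reflection along a ray $\alpha$. It maps the rays at $v$ compatible with $\alpha$ bijectively to the rays at $v+\alpha$ compatible with $-\alpha$. This is the \emph{local mirror} of the edge.

A clique $A$ spans a simplex, as the vector $u=\sum A/(|A|+1)$ shows. If every ray of a face $G_1$ spans a square with every ray of a face $G_2$, then $G_1\times G_2$ is a face. Indeed, no ray is joined to rays of both, so by \eqref{eq:empty} we may take $u=c_{G_1}+c_{G_2}-2v$.

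Call a pair of rays \emph{narrow} if its inner product lies in $(-\frac12,0)$, and \emph{wide} if it lies in $(-1,-\frac12)$.

\begin{lem}\label{lem:pairs}
Let $\alpha,\beta$ be rays with $\ip\alpha\beta=-\varepsilon$.
\begin{enumerate}
\item[(a)] No pentagon shares an edge with a triangle.
\item[(b)] If the pair is narrow, then either it spans a pentagon, or the rays joined to both form a clique $A$ of size $n\ge2$, with $\varepsilon=1/(n+1)$ and $\alpha+\beta=2\varepsilon\sum A$.
\item[(c)] Suppose that all narrow pairs span pentagons and that $\alpha,\beta$ is wide. Let $A$ consist of the $i$ rays joined to $\alpha$ and orthogonal to $\beta$, and $B$ of the $j$ rays joined to $\beta$ and orthogonal to $\alpha$. These are cliques, and each pair in $(A\cup\{\alpha\})\times(B\cup\{\beta\})$ other than $(\alpha,\beta)$ spans a square. Either some face contains all these rays, or $\varepsilon=h_ih_j$ and
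\begin{equation}\label{eq:seam}
h_j\Bigl(\alpha-\frac{\sum A}{i+1}\Bigr)+h_i\Bigl(\beta-\frac{\sum B}{j+1}\Bigr)=0 .
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(a) At the common edge the pentagon has no twin. It is adjacent to no triangle, as they would lie in a special polyhedron. Repeated use of Lemma \ref{lem:twin}(b) shows that every triangle on the edge is opposite to the pentagon. So all other directions are orthogonal to both. By Lemma \ref{lem:tile}(c), there are adjacent tiles that are the products of the two polygons with a face $Y$. Around $Y$ they leave $192\dg$. Next to a ray orthogonal to $Y$, a tile has the angle $60\dg$, $90\dg$ or at least $108\dg$, and in the first case it ends at another such ray. So the remainder is $60\dg+132\dg$ or $60\dg+72\dg+60\dg$. But compatible rays do not meet at $132\dg$ or $72\dg$.

(b) The rays of $A$ have the same projection to the plane of $\alpha,\beta$, of squared length greater than $1/2$. So they are pairwise joined. Let $x,z$ be the directions of $\alpha,\beta$ at the simplex spanned by $A$. A twin as in Lemma \ref{lem:twin}(b), where $\lambda=1$, would be a further ray joined to both. So $x,z$ are adjacent or opposite. Adjacent directions lie in a pentagon if $n=0$. If $n>0$, they lie in a polytope of type $H_3$ or $H_4$ with two adjacent simplex facets, which is special. Opposite directions give the stated formulas. In that case $x$ has no twin, since its ray would have inner product $(n-1)/(2n+2)$ with $\beta$. Neither has $z$.

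(c) By (a), a ray in a triangle is in no narrow pair. No ray is joined to both $\alpha$ and $\beta$, since $|\alpha+\beta|<1$. Let $a\in A$ and $b\in B$. If $\gamma$ were joined to $a$ and $\beta$, the inner products of $\alpha$ with the rays $\gamma$ and $a+\beta-\gamma$ would be non-positive with sum $\frac12-\varepsilon$. This gives a narrow pair. So $a,\beta$ span a square, and likewise $\alpha,b$. Thus $a,b$ are not joined, and $\ip{\alpha-a}{\beta-b}\ge-1$ forces $\ip ab=0$. If $\gamma$ were joined to $a$ and $b$, then $\gamma$ or $a+b-\gamma$ would be joined to $\alpha$ and $b$. So $a,b$ span a square. Two rays $a,a'\in A$ that are not joined are orthogonal, as $\alpha\ne a+a'$. Then the ray $a+a'-\alpha$ has the impossible inner product $\varepsilon$ with $\beta$. So $A$ and $B$ are cliques.

Now $A\cup B$ spans a face $\Delta_i\times\Delta_j$, at which $\alpha,\beta$ give directions $x,z$. A twin of $x$ is given by a ray $\alpha'\notin A$ joined to $\alpha$. If it is as in Lemma \ref{lem:twin}(b), or if $z=-x$, then $\ip{\alpha'}\beta\ge-\varepsilon/2$. Hence $\alpha'\perp\beta$, a contradiction. The same holds for $z$. So $x,z$ are adjacent, or they are opposite and have no twins. The latter gives \eqref{eq:seam}.
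\end{proof}

In the second alternative of (b) or (c) we call the configuration a \emph{seam}, of type $n$ or $(i,j)$. Its linear relation shows that $\alpha,\beta$ are incompatible. Its \emph{base} is the face $\Delta_n$ or $\Delta_i\times\Delta_j$, and $U$ denotes the span of its rays. If the first alternative of (c) holds and $A\cup B\neq\emptyset$, then $\varepsilon\in\{1/\sqrt2,\cos36\dg\}$ by Lemma \ref{lem:tile}(d).

At the base of a seam, all directions other than $\pm x$ are orthogonal to $x$. By Lemma \ref{lem:tile}(b),(c), the tiles containing the base are the products of its two covers $\pm x$ with faces $Y$, whose cones fill $U^\perp$. For $j=0$ we must add that $\beta$ spans a square with each ray $y$ of $Y$. Otherwise a ray $\gamma$ joined to both, and its partner $\beta+y-\gamma$, would be orthogonal to $A$, and $\ip\gamma\alpha=-h_i/2$ would give a narrow pair.

A ray outside $U$ is therefore joined to a ray of some $Y$. So it is not joined to a ray that spans squares with the rays of all the $Y$. In particular,
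\begin{equation}\label{eq:inU}
\text{a ray joined to a ray of a seam lies in }U.
\end{equation}
If $\T$ has seams, we now let $\varepsilon$ be the least value occurring, and call the seams with this value \emph{principal}.

\begin{lem}\label{lem:hexagon}
Let $pp'p''$ be a triangle with a coplanar hexagon on the edge $pp''$. Suppose that the ray $\xi=p''-p$ is in no narrow pair at $p$. Then $\alpha=p-p'$ has inner product in $\frac12\Z$ with every ray at $p'$.
\end{lem}

\begin{proof}
At $p$ the hexagon is spanned by $\xi$ and $\alpha$, so both $\pm\alpha$ are rays there. A ray with an opposite ray has all its inner products in $\frac12\Z$. Let $\rho\neq\alpha$ be a ray at $p$ incompatible with $-\alpha$. Then $\ip\rho\alpha=1/2$. Moreover $w=\rho-\alpha$ is a ray, since otherwise $u=w$ defines a face containing $\rho$ and $-\alpha$.

By \eqref{eq:empty} we have $\ip\rho\xi<0$, so $\ip w\xi\in\{0,-\frac12\}$. If $w\perp\xi$, the cross-polytope of Lemma \ref{lem:right} contains the triangle. Its mirror exchanging $p',p''$ takes $w$ to a ray violating \eqref{eq:hex}. So $\rho=-\xi$, and $\rho$ has an opposite ray.

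Thus the local mirror maps all pairs at $p$ with inner product outside $\frac12\Z$ to such pairs at $p'$ not containing $\alpha$. The two vertices have equally many such pairs, so none at $p'$ contains $\alpha$.
\end{proof}

We next determine the tiles beside a principal seam. Let its type be $(i,j)$ with $i\ge1$ and $i+j\ge2$, or $n$. In the latter case put $i=n$ and $B=\emptyset$. Write $\alpha_0=\alpha$ and $A=\{\alpha_1,\dots,\alpha_i\}$, and let $Q$ be the simplex spanned by $B$. For $1\le a\le i$, let $F_a$ be the tile across the facet of $\Delta_{i+1}\times Q\times Y$ that omits $\alpha_a$.

\begin{lem}\label{lem:star}
For each $a$ and $Y$ one of the following holds.
\begin{enumerate}
\item[(i)] $F_a=D\times Q\times Y$, where $D$ is the hypersimplex with rays $\alpha_b$ and $\alpha_b-\alpha_a$, $b\ne a$.
\item[(ii)] The type is $(j+1,j)$ and $F_a=\Delta_i\times Q'\times Y$. There is a unit vector $z\in U$ with $\ip z{\alpha_a}=-\varepsilon$, orthogonal to the other $\alpha_b$, and with $\ip zy=-1/2$ for all $y\in B\cup\{\beta\}$. Either $z$ is a ray of $Q'$ spanning a hexagon with each such $y$, or the vectors $y$, $y+z$ are the rays of a hypersimplex with the facet $Q'$.
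\item[(iii)] The type is $(1,2)$, and the tile across $\Delta_3\times Y$ has the angle $120\dg$ at $Q\times Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $k=i+1$ and $\theta_k=\arccos(1/k)$. Let $G$ be the face of codimension 2 obtained by omitting $\alpha_0$ and $\alpha_a$. In its normal plane, place the direction of $\alpha_a$ at $0\dg$ and that of $\alpha_0$ at $\theta_k$. Both rays have projections of length $h_{i-1}$, and $h_{i-1}\sin\theta_k=h_i$. Let $\varphi$ be the angle of $F_a$ at $G$, so that the next direction is at $\theta_k+\varphi$. Let $r$ be a ray of the corresponding cover not in $G$, and $q$ the length of its projection. By Lemma \ref{lem:tile}(b), or for $k=2$ because $\alpha_0$ is in no narrow pair, there are three possibilities:
\[
\varphi=\theta_k;\qquad \varphi=90\dg\text{ and }r\perp\alpha_b\text{ for }b\ne a;\qquad \varphi\ge180\dg-\theta_k .
\]

\emph{Type $n$.} The direction of $\beta$ is at $-\theta_k$. If $\varphi=\theta_k$, then $\ip r\beta=(k-5+4/k^2)/(2k-2)$. For $k=3$ this is $-7/18$, contrary to Lemma \ref{lem:pairs}. For $k=4$ it is $-1/8$, contrary to the choice of $\varepsilon$. For $k\ge5$ it lies in $(0,\frac12)$.

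If $\varphi=90\dg$, the remaining angle up to $\beta$ is less than $\theta_k+60\dg$, so it belongs to a single tile. As $\ip r\beta=-2qh_i/k\ge-0.55$, this inner product is $-1/2$. Hence $k=3$ and $q^2=27/32$. Reflecting $r$ along the edge $\beta-\alpha_b$ of this tile, $b\neq0,a$, gives a ray joined to $r$. So the nonzero inner products of $r$ with the rays of $Y$ have modulus at least $1/2$. Thus $q=1$ or $q^2\le3/4$, a contradiction.

So $\varphi\ge180\dg-\theta_k$. The same holds on the side of $\beta$, hence equality holds.

\emph{Type $(i,j)$.} The direction of $\beta$ is at $270\dg$. Let $\varphi=\theta_k$. If $k=2$, then (i) holds. If $k\ge3$, then $-\ip r\beta=2\varepsilon/k$ is less than both $\varepsilon$ and $0.55$, and differs from $1/2$. This is impossible by Lemmas \ref{lem:tile}(d) and \ref{lem:pairs}.

If $\varphi>180\dg-\theta_k$, the next direction is a twin of that of $\beta$. With $l=j+2$ we get $-\ip r{\alpha_0}=h_{k-2}h_{l-2}\sin(\theta_k+\theta_l)$. This is symmetric and decreasing in $k,l$. It equals $0.658$, $0.572$, $0.524$ for $\{k,l\}=\{2,3\},\{2,4\},\{2,5\}$, and it is below $1/2$ for $\{2,6\}$ and $\{3,3\}$. None of these values is possible for the compatible pair $r,\alpha_0$.

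Let $\varphi=90\dg$. The remaining angle $180\dg-\theta_k$ belongs to a single tile $F'$, as two angles of $60\dg$ would need $(i,j)=(1,0)$. With $f=\sum_{y\in B}\ip ry$ we have
\[
\ip r{\alpha_a}=-qh_i,\qquad \ip r\beta=\frac f{j+1}-\frac{qh_j}k .
\]
If $r\perp B$, then $r,\beta$ span a pentagon. This forces $j=0$, $k=3$ and $q=3\cos72\dg$. But then $qh_i=0.757$ is less than $\varepsilon$, and is not a value from Lemma \ref{lem:tile}(d).

So the $j+1$ numbers $0$, $\ip ry$ ($y\in B$) are not all equal. They fall into two groups separated by a gap of at least $1/2$. The squared length of the projection of $r$ to $Q$ is twice the sum of their squared deviations from their mean. Hence $q\le h_j$, and equality implies $2f\in\{\pm1,\pm j\}$. Thus $qh_i\le\varepsilon\le3/4$. Since $\alpha_0$ is joined to $\alpha_a$ and orthogonal to $r$, Lemma \ref{lem:pairs}(c) leaves three cases.

If $qh_i=1/\sqrt2<\varepsilon$, then $i=j=1$ and $q^2=2/3$. The projection of $r$ to $Y$ then has squared length $1/12<\cos^272\dg$, which is impossible.

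Let $qh_i=1/2$. The vector $\alpha_a+r$ is not a ray: it would be joined to $\alpha_0$ and $r$, and so lie in $F_a$, whereas its direction is at $\theta_k/2$. So it defines a face containing $\alpha_a,\alpha_0,r$. Reflecting $r$ along $\alpha_0-\alpha_a$ gives the ray $r+\alpha_a-\alpha_0$. Its inner product with $\beta$ is $\ip r\beta+\varepsilon$, where $\ip r\beta\in\{\frac12,0,-\frac12,-\frac1{\sqrt2},-\cos36\dg\}$. This is possible only if $\varepsilon=-\ip r\beta=1/\sqrt2$, so that $ij=2$. Type $(2,1)$ would give $f=-h_1/h_2<-1$. So (iii) holds.

Finally let $qh_i=\varepsilon$, so $q=h_j$. Then $\ip r\beta=(2f-(j+2)/k)/(2j+2)$ is rational, and hence lies in $\frac12\Z$. Therefore $(j+2)/k$ is $1$ or $j$. So either (iii) holds, or $i=j+1$. In the latter case equality holds in Lemma \ref{lem:tile}(b) for $F'$, which gives (ii).

\emph{The case $\varphi=180\dg-\theta_k$, for both types.} If $k\ge3$, Lemma \ref{lem:tile}(b) gives (i) or a hexagon spanned by $\alpha_0,-\alpha_a$. If $k=2$, then $\ip r{\alpha_0}=-q/2$ forces $r=-\alpha_a$, and $\alpha_0,r$ span squares with all rays of $G$. The face defined by $u=\alpha_0+r$ is vertex-transitive and contains the orbit of $v$ under its mirrors for $\alpha_0,r$. So it is again a hexagon unless it has a further ray $\gamma$, say joined to $\alpha_0$ and orthogonal to $r$. Reflecting $r$ along $\gamma-\alpha_0$ then gives the ray $u-\gamma$, which is joined to $r$. Both $\gamma$ and $u-\gamma$ have non-positive inner products with the rays of $G$, and $u\perp G$. So $\gamma\perp G$, which gives $|\gamma|^2=1/3$, a contradiction.

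It remains to exclude the hexagon. The vertex $p'=v+\alpha_a$ lies in the base. So, with $p=v+\alpha_0$, the ray $p-p'$ has inner product $-\varepsilon$ with some ray at $p'$. For type $(i,j)$ this contradicts Lemma \ref{lem:hexagon} with $p''=v$. For type $n$ take $b\ne0,a$. By \eqref{eq:hex}, $\alpha_0-\alpha_b$ is not a ray at $v$, so $\alpha_0,-\alpha_b$ also span a hexagon. Hence $\pm(\alpha_0-\alpha_b)$ are rays at $p$. By the symmetry of $F_a$, Lemma \ref{lem:hexagon} now applies with $p''=v+\alpha_b$.
\end{proof}

Call $\alpha_a$ \emph{open} if (i) holds for every $Y$, and \emph{closed} otherwise. The same terms apply to the rays of $B$, with the two sides exchanged.

\begin{lem}\label{lem:figure}
The span $U$ of a principal seam is the span of a component $C$ of $E_v$. This component is $L_{p,q}$, $M_p$, $X_p$ or $\Phi$, or it is planar and has no two adjacent squares.
\end{lem}

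\begin{proof}
For type $(1,0)$, place $\alpha_0,\alpha_1,\beta$ at $0\dg,60\dg,150\dg$. A ray outside $U\cup U^\perp$ lies in a triangle. By \eqref{eq:inU}, its projection to $U$ lies between $240\dg$ and $270\dg$, and it is shorter than 1. So the ray forms a narrow pair with $\alpha_0$ or $\beta$, which is impossible. Thus $C$ is planar. If it has two adjacent squares, it is $3.3.3.4.4=L_{1,0}$ or $3.4.4.6$, and Lemma \ref{lem:hexagon} excludes the latter.

For the other types we first show that $E_v$ contains one of the four figures. For type $n$ all $\alpha_a$ are open on both sides. The narrow pair $\alpha-\alpha_a,\beta-\alpha_a$ is joined to the $n-1$ rays $\alpha_b-\alpha_a$, $b\ne0,a$. By Lemma \ref{lem:pairs}(b) there is one more such ray, namely $-\alpha_a$. This gives $M_n$.

Now let the type be $(i,j)$ with $i+j\ge2$. We show:
\begin{itemize}
\item[$(*)$] If $\alpha_a$ is open and $\xi=\alpha_0-\alpha_a$, then either $-\alpha_a$ is a ray, or $i=j+1$ and $\beta,\xi$ form a principal seam of type $(i,j)$ with span $U$. In the latter case this seam has a closed ray, and its second clique is $\{\alpha_b-\alpha_a:b\ne0,a\}$.
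\end{itemize}
We have $\ip\xi\beta=-\varepsilon$. Suppose that this pair is compatible. As $\varepsilon^2$ is rational, $\varepsilon=1/\sqrt2$, and so there is some $y\in B$. Reflecting in the face given by Lemma \ref{lem:pairs}(c), we get the ray $\xi'=\xi+\sqrt2(\beta-y)$. It satisfies $\xi'\perp\xi$ and $\ip{\xi'}{\alpha_0}=\ip{\xi'}{\alpha_a}=-1/2$. If $\alpha_0+\xi'$ were not a ray, it would define a face containing $\alpha_0,\xi,\xi'$. Reflecting $\xi'$ along $\alpha_0-\xi$ would give the ray $\alpha_a+\xi'$. This is orthogonal to $\alpha_0$, and both are joined to $\alpha_a$. So by Lemma \ref{lem:right}, $\alpha_0+\xi'$ is a ray after all. It is joined to $\xi$ and $\xi'$, so $\xi+\xi'-(\alpha_0+\xi')=-\alpha_a$ is a ray.

Otherwise $\xi,\beta$ form a seam of some type $(i',j')$ with $i'\ge i-1$, $j'\ge j$ and $h_{i'}h_{j'}=h_ih_j$. As $\xi$ spans squares with the rays of all the $Y$, this seam lies in $U$. So $i'+j'\le i+j$. If $(i',j')=(i,j)$, then \eqref{eq:seam} shows that its one unknown ray is $-\alpha_a$. The only other solution is $(i',j')=(i-1,j+1)$ with $i=j+1$. Then there is a ray $\beta'$ joined to $\beta$ and to all of $B$, with the same inner product with every $\alpha_b$. By \eqref{eq:seam} this inner product is negative. So $\beta-\beta'$ is not a ray, as it would be joined to $\beta$ and $\alpha_a$. Thus $\beta'$ is closed, which proves $(*)$.

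If no principal seam with span $U$ has a closed ray, $(*)$ applied to both sides gives $L_{i,j}$. Otherwise choose a seam with a closed ray. By Lemma \ref{lem:star} we may take its type to be $(j+1,j)$, $j\ge1$.

Suppose first that a ray of $B$ is closed, so that $j=1$ and $B=\{y\}$. For some $Y$, the tile across $\Delta_3\times Y$ has the angle $120\dg$ at one triangle of $\Delta_3$. By its mirrors, it has this angle at all four. At the triangle omitting $\alpha_a$, this tile and $\Delta_3\times Q\times Y$ leave $150\dg$. In case (i), $F_a$ takes $90\dg$ and leaves $60\dg$ next to an octahedron. In the hexagon case of (ii) it leaves $30\dg$. Both contradict Lemma \ref{lem:tile}(a). So $\alpha_1$ and $\alpha_2$ are both closed, in the hypersimplex case of (ii).

Suppose instead that all rays $y\in B$ are open. Then the rays $\beta-y$ and \eqref{eq:hex} exclude the hexagon case of (ii). Two closed rays of $A$ give rays $y+z$, $y+z'$ with inner product $(j-1)/(2j+2)$, so they occur only for $j=1$.

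Consider the case that exactly one ray $\alpha_b$ is closed. By $(*)$, the side of $\beta$ has its whole fibre and wing. By (ii) the vectors $y+z$, $y\in B\cup\{\beta\}$, are rays. So is $z=(\beta+z)+(-y)-(\beta-y)$, by Lemma \ref{lem:right}. This is the obtuse family of $X_j$. Now let $a\ne0,b$. If the second alternative of $(*)$ holds, apply the present discussion to the new seam. Either it has two closed rays in its larger clique, a case treated next, or its second clique lies in a fibre. The latter is impossible: $\alpha_b-\alpha_a$ has inner product $-\varepsilon$ with $z$, so it has no opposite ray. Hence $-\alpha_a$ is a ray, and we obtain the acute family of $X_j$.

There remains type $(2,1)$ with both rays of $A$ closed, in the hypersimplex case. In suitable coordinates $y=e_1$, and $\beta$ and the two rays $y+z$ are $\beta_c=\omega-e_c$, $c=2,3,4$. The tetrahedron has the rays $\eta_c=-(e_a+e_b)/\sqrt2$, where $\{a,b,c\}=\{2,3,4\}$. Lemma \ref{lem:right} gives the rays $e_c$ and then $\omega-e_1$. The vector $\omega$ is not a ray, since it would lie in the octahedron given by (ii). Hence $\beta_b-e_1$, which would be joined to $e_a$ and $e_c$, is not a ray either.

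The cliques of the wide pair $\eta_c,e_a$ contain $\eta_a$ and $\beta_b$. If the pair is compatible, reflection along $e_a-\beta_b$ gives the ray $-(e_1+e_c)/\sqrt2$. If it is a seam, its one further ray lies in $U$ by \eqref{eq:inU}. That ray is $-(e_1+e_b)/\sqrt2$, because the only alternative is $\beta_b-e_1$. In both cases Lemma \ref{lem:right} completes $\Phi$.

So $E_v$ contains a figure $C$ from the list. Its rays positively span $U$, and each belongs to a seam with span $U$. By \eqref{eq:inU}, every ray lies in $U$ or $U^\perp$. Suppose that $\gamma\in U$ is a ray not in $C$. It lies in the cone of a tile of the model tiling for $C$.

For $C=\Phi$, write $\gamma=\sum\lambda_\rho\rho$ over the rays of that tile, with $\lambda_\rho\ge0$. Then $1=|\gamma|^2\le\frac12\sum\lambda_\rho$, and the right side is at most the circumradius of the tile. This is less than 1 except for the 24-cell, where equality forces $\gamma=\omega$. That was excluded above.

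In $L_{p,q}$ and $X_p$, any two orthogonal rays from different families belong to a common seam, so $\gamma$ is not joined to both. Hence in these figures, as in $M_p$, $\gamma$ lies in the cone of a maximal hypersimplex of one family. Its inner products with the rays $[ab]$, $a\in I$, $b\notin I$, have the form $\lambda_a+\mu_b\in\{0,\frac12\}$, with $\lambda,\mu$ nonnegative and nonzero. So they all equal $1/2$. For a simplex this gives $|\gamma|<1$. Any other such hypersimplex contains an octahedron $\alpha_0,\alpha_b,\alpha_0-\alpha_a,\alpha_b-\alpha_a$ beside a seam of $C$. Here (ii) is impossible, as $\ip{\alpha_0-\alpha_a}z=\varepsilon$. So the octahedron is a face by (i), and $\gamma$ contradicts Lemma \ref{lem:right}.
\end{proof}

When there are no seams, the only incompatible pairs are opposite rays and pairs whose sum is a ray.

\begin{lem}\label{lem:sum}
Suppose that $\T$ has no seam and that $\alpha$, $\beta$, $\gamma=\alpha+\beta$ are rays. Then either $-\alpha,-\beta,-\gamma$ are rays, or the plane $U$ of $\alpha,\beta$ is the span of a component.
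\end{lem}

\begin{proof}
Let $N$ be the set of rays joined to $\gamma$, and put $w^*=\gamma-w$. Then $N=N_\alpha\cup N_\beta$, where $N_\alpha$ consists of $\alpha$ and the rays joined to $\alpha$ and orthogonal to $\beta$, and $N_\beta$ is defined symmetrically. Inner products within $N$ lie in $\frac12\Z$.

We claim that $N^*=N$. Suppose that $w\in N_\alpha$ and $w^*\notin N$. By Lemma \ref{lem:right}, a joined pair $a\in N_\alpha$, $b\in N_\beta$ gives the ray $a'=\alpha+b-a\in N_\alpha$, and then the ray $a'+\beta-b=a^*$. An orthogonal pair $a,a'\in N_\alpha$ gives the ray $a+a'-\alpha\in N_\beta$, which is joined to $a$. So $w$ is joined to the rest of $N_\alpha$ and orthogonal to $N_\beta$. Then no joined pair $a,b$ exists, since $a'$ would be orthogonal to $w$. Thus the vectors of $N_\alpha\cup N_\beta^*\cup\{\gamma\}$ have pairwise inner products $1/2$, and are linearly independent.

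So some nonzero vector $\psi$ in their span is orthogonal to $\gamma$ and has nonnegative inner product with all of $N$. Some polygon $\gamma,y$ has $\ip\psi y<0$. It is not a triangle, so by Lemma \ref{lem:twin}(a) its direction at the edge $\gamma$ is orthogonal to those of $\alpha,\beta$. Hence $\ip y\alpha=\ip y\beta=\ip y\gamma/2$, which must be 0. So $y,\gamma$ span a square. Some ray of $N$, say $a\in N_\alpha$, has $\ip ay=-c<0$. The vector $a+y$ is not a ray joined to $y$ and $\gamma$, so a face contains $a,y,\alpha$. Reflection along $a-\alpha$ gives the ray $y'=y+2c(a-\alpha)$, with $\ip{y'}\beta=c$. So $c=1/2$, and $y'+\gamma-\beta=a+y$ is a ray. This contradiction proves the claim.

Let $N\ne\{\alpha,\beta\}$. Every $w\in N$ is joined to some $w'\in N$. Lemma \ref{lem:right}, applied to $w$ and $w'^*$, gives the ray $w-w'$. So $w$ is also a sum of two rays and is joined to a third, and the claim applies to it. It gives the ray $w-\gamma$, and applied once more the ray $(w-\gamma)-w=-\gamma$. For $w=\alpha,\beta$ we get $-\beta,-\alpha$.

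Let $N=\{\alpha,\beta\}$. The two triangles are opposite and have no twins. As for seams, the tiles on the edge $\gamma$ are their products with faces $Y$, and \eqref{eq:inU} holds for $\alpha,\beta,\gamma$. Suppose that a ray $\delta$ lies outside $U\cup U^\perp$. It is joined to a ray $y$ of some $Y$. Its inner products with $\alpha,\beta$ are 0 or at most $-1/2$, so we may assume $\delta\perp\alpha$ and $\ip\delta\gamma=-c<0$. As $\gamma+\delta\notin N$, a face contains $\gamma,\delta,\alpha,y$, and $\gamma'=\gamma+2c(\delta-y)$ is a ray. It lies outside $U$ and is joined to $\alpha$, a contradiction.
\end{proof}

The last lemma passes from local mirrors to global ones, by the identity used in \cite[Lemma 2.5]{Marc}.

\begin{lem}\label{lem:mirror}
If $E_{v+\alpha}=s_\alpha E_v$ for every vertex $v$ and every $\alpha\in E_v$, then $\T$ is Wythoffian.
\end{lem}

\begin{proof}
Let $\sigma_{pq}$ be the reflection in the bisector of an edge $pq$. Suppose that an isometry $\sigma$ maps a vertex $p$ and its neighbours onto a vertex and its neighbours. For a neighbour $q$ of $p$ we have $\sigma=\sigma_{\sigma(p)\sigma(q)}\,\sigma\,\sigma_{pq}$, so $\sigma$ has the same property at $q$. By connectivity, $\sigma$ is a symmetry. So all the $\sigma_{pq}$ are symmetries. They generate a discrete reflection group that is transitive on the vertices.
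\end{proof}

\begin{thm}\label{thm:main}
For a tiling $\T$ of $\R^d$ the following statements are equivalent:
\begin{enumerate}
\item[(i)] $\T$ is uniform and its tiles are standard.
\item[(ii)] $\T$ is a product of Wythoffian tilings, vertex-transitive laminates, hinged tilings, snub hexagonal tilings and snub 24-cell honeycombs.
\end{enumerate}
For $d\le4$ the condition on the tiles in (i) holds automatically.
\end{thm}

\begin{proof}
Clearly (ii) implies (i). For the converse, by Lemma \ref{lem:split} and induction it suffices to find one factor of the stated kind. By Lemma \ref{lem:special} we may assume that there is no special face.

Suppose first that there is no seam, and that whenever $\alpha,\beta,\alpha+\beta$ are rays, so are their negatives. We verify the hypothesis of Lemma \ref{lem:mirror}. Let $\beta$ be incompatible with $\alpha$ at $v$. If $\alpha+\beta$ is a ray, the edge $\alpha$ lies in two coplanar triangles. So both its ends are surrounded by six triangles in that plane, and $s_\alpha\beta$ and $\alpha$ are rays at $v+\alpha$. If the edge lies in no two coplanar triangles, then at either end only its opposite ray can be incompatible with it. So $\beta=-\alpha$, and $\alpha$ is a ray at $v+\alpha$ because $|E_{v+\alpha}|=|E_v|$. Hence $\T$ is Wythoffian.

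Otherwise we choose a component $C$ of $E_v$, with span $U$. If there are seams, we take the component of a principal seam. If not, Lemma \ref{lem:sum} gives a planar component with two adjacent triangles that is not $3.3.3.3.3.3$. A triangle next to a square would give a seam, so it is $3.3.3.3.6$ or $3.3.6.6$.

\begin{claim}\label{cl:transport}
Let $\alpha\in E_v$. If $\alpha\notin C$, then $C$ is a component at $v+\alpha$. If $\alpha\in C$, then the component of $-\alpha$ at $v+\alpha$ is congruent to $C$.
\end{claim}

\begin{proof}
If $\alpha\notin C$, it spans squares with all rays of $C$. So the rays and faces of $C$ are present at $v+\alpha$. By Lemma \ref{lem:figure} or \ref{lem:sum} they form a component there. Thus the components congruent to $C$ that do not contain the edge correspond bijectively at its two ends. The total number of components congruent to $C$ is the same at both ends.
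\end{proof}

\begin{claim}
If $C$ is not $L_{p,q}$ or $M_p$, then $\T$ has a factor with the rays $C$, and this factor is listed in (ii).
\end{claim}

\begin{proof}
Let $\alpha\in C$, other than the diagonal of $X_p$. The rays of $C$ compatible with $\alpha$ are connected and span $U$. Indeed, if $C$ is planar, $\alpha$ lies in a polygon that is not a square. In $\Phi$ it lies in a 16-cell or a 24-cell. In $X_p$ it lies in a maximal hypersimplex of its own family, and spans squares with a wing of the other. By the local mirror and Claim \ref{cl:transport}, the component of $-\alpha$ at $v+\alpha$ spans $U$. The end of the diagonal is reached by two wing edges. So every vertex has a component congruent to $C$ spanning $U$, and Lemma \ref{lem:split} gives the factor.

If $C$ is planar, the factor is one of the 11 planar uniform tilings, which all appear in (ii). The figure $\Phi$ is determined by its eight rays and also by its six rays, since they generate polar cones. So for $C=\Phi$, Lemma \ref{lem:mirror} applies to the factor.

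Let $C=X_p$. Each family consists of all the roots of a system of type $A_{p+2}$ whose projections to the plane of the rhombi lie in a given sector. This root system is generated by the edges of any maximal hypersimplex of the family. If $\alpha$ is a fibre ray, the whole other family is present at $v+\alpha$, and it determines both sectors. So the figure at $v+\alpha$ is again $C$.

It follows that a wing ray $\alpha$ is also a ray at $v+\gamma$ for each fibre ray $\gamma$. So both fibres are present at $v+\alpha$. They are the fibres there, because only fibre rays have opposite rays. A maximal hypersimplex containing the edge now determines the family of $-\alpha$. The other family is determined by its sector and by the wing orthogonal to $\alpha$, which is present at both ends. So the figure at one vertex determines the factor, which must be the hinged tiling.
\end{proof}

\begin{claim}
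If $C$ is $L_{p,q}$ or $M_p$, then $\T$ has a laminate as a factor.
\end{claim}

\begin{proof}
Call the hyperplane through $v$ parallel to the fibres and to $U^\perp$ horizontal. Each fibre ray $\alpha$ lies in the base of a principal seam. The same base and its two covers give a principal seam at $v+\alpha$, and they determine its fibres and wings. So the component there is again $C$. By Claim \ref{cl:transport}, $C$ is also preserved along the other horizontal edges. At each vertex so reached, the horizontal faces fill a neighbourhood in the hyperplane. Hence they tile the hyperplane. By the proof of Lemma \ref{lem:split}, each fibre gives a factor $\A_p$ of this tiling $\mathcal B$. The tiles on either side form a layer over $\mathcal B$, whose far boundary is a translate of $\mathcal B$.

Let $\alpha$ be a ray of the wing over $\A_p$. Its edge lies in the base of no principal seam, and in exactly $2p$ triangles. So $-\alpha$ lies in a wing over a fibre of rank $p$ at $v+\alpha$. The roots of $\A_p$ are rays there, have opposite rays, and lie in the family of $-\alpha$. So they form this fibre, and the horizontal hyperplane at $v+\alpha$ is parallel to that at $v$.

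Repeating this, we see that $\T$ is a stack of layers over $\mathcal B$. The factors $\A_p$, $p\geq1$, that are used are prime factors of $\mathcal B$, so any two are equal or orthogonal. Thus $\T$ is the product of a laminate with the unused factors of $\mathcal B$.
\end{proof}

This factor is vertex-transitive by Lemma \ref{lem:split}, and the proof is complete.
\end{proof}

\begin{cor}\label{cor:count}
There are exactly 28 uniform tilings of $\R^3$ and exactly 146 of $\R^4$.
\end{cor}

\begin{proof}
We count the prime tilings. In $\R^1$ there is one. A prime Wythoffian tiling determines its group $W$, which is irreducible. So these tilings correspond to the ring patterns on connected affine diagrams with a ring in every odd-connected class, up to symmetry of the diagram. The diagrams $\tilde A_2,\tilde C_2,\tilde G_2$ give $3+1+3$. The diagrams $\tilde A_3,\tilde B_3,\tilde C_3$ give $5+5+2$. The diagrams $\tilde A_4,\tilde B_4,\tilde C_4,\tilde D_4,\tilde F_4$ give $7+11+5+9+21$.

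Consider a prime uniform laminate that is not Wythoffian. It uses every factor of positive dimension of its base, and all its vertices have the same component $L_{p,q}$ or $M_p$. This component determines the layers. So a laminate of this kind is uniform exactly when the symmetries of its sequence of layers, combined with symmetries of the base, are transitive on the gaps between the layers.

Write $0$ for the layer of prisms, $x,y,z$ for the layers of factors $\A_1$, and $a,\bar a$ for the two layers of a factor $\A_p$, $p\ge2$. If layers of two different ranks alternate, the sequence must be symmetric about each of its terms. If only $x,y,z$ occur, the property that the two neighbours of a term agree has period 2. This leaves the following periods:
\[
\begin{array}{c|c|c|c|c}
\A_1&\A_2\text{ or }\A_3&\A_1^2&\A_2\times\A_1&\A_1^3\\ \hline
x0&a\bar a,\ a0,\ a0\bar a0&xy,\ x0y0&ax,\ ax\bar ax&xyz,\ xyxz,\ x0y0z0
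\end{array}
\]
Each has the required symmetries. So the numbers of prime tilings are
\[
\begin{array}{c|cccc|c}
d&\text{Wythoffian}&\text{laminates}&\text{hinged}&\text{snub}&\text{total}\\ \hline
2&7&1&1&1&10\\
3&12&5&0&0&17\\
4&53&8&1&1&63
\end{array}
\]
Prime factors are unique. Hence $\R^3$ has $17+10+1=28$ uniform tilings, and $\R^4$ has $63+17+\binom{11}2+10+1=146$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{And} A. Andreini, Sulle reti di poliedri regolari e semiregolari e sulle corrispondenti reti correlative, Mem. Soc. Ital. Sci. (3) 14 (1905), 75--129.
\bibitem{CG} J. H. Conway and M. J. T. Guy, Four-dimensional Archimedean polytopes, Proc. Colloquium on Convexity (Copenhagen, 1965), 38--39.
\bibitem{Cox35} H. S. M. Coxeter, Wythoff's construction for uniform polytopes, Proc. London Math. Soc. (2) 38 (1935), 327--339.
\bibitem{Cox73} H. S. M. Coxeter, \emph{Regular Polytopes}, 3rd ed., Dover, 1973.
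\bibitem{Cox85} H. S. M. Coxeter, Regular and semi-regular polytopes II, Math. Z. 188 (1985), 559--591.
\bibitem{Del} B. Delaunay, Sur la sph\`ere vide, Bull. Acad. Sci. URSS (1934), no. 6, 793--800.
\bibitem{DS} M. Deza and M. Shtogrin, Uniform partitions of 3-space, their relatives and embedding, European J. Combin. 21 (2000), 807--814.
\bibitem{GaS} K. R. Gabriel and R. R. Sokal, A new statistical approach to geographic variation analysis, Syst. Zool. 18 (1969), 259--278.
\bibitem{Gru} B. Gr\"unbaum, Uniform tilings of 3-space, Geombinatorics 4 (1994), 49--56.
\bibitem{GS} B. Gr\"unbaum and G. C. Shephard, \emph{Tilings and Patterns}, Freeman, 1987.
\bibitem{Joh} N. W. Johnson, Convex polyhedra with regular faces, Canad. J. Math. 18 (1966), 169--200.
\bibitem{Marc} T. Marc, Mirror graphs: graph theoretical characterization of reflection arrangements and finite Coxeter groups, European J. Combin. 63 (2017), 115--123.
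\bibitem{Mart} B. Martelli, An introduction to Coxeter polyhedra, arXiv:2601.07552.
\bibitem{Mol} M. M\"oller, \emph{Vierdimensionale Archimedische Polytope}, dissertation, Universit\"at Hamburg, 2004.
\bibitem{Ols} G. Olshevsky, Uniform panoploid tetracombs, manuscript, 2006.
\end{thebibliography}

\end{document}
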